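# The approximability of robust assignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** The robust assignment problem asks for a cheapest subgraph of a bipartite graph that contains a perfect matching in every listed failure scenario. We show that with single-edge scenarios the problem is equivalent, up to a constant factor, to Directed Steiner Tree. This improves the approximation ratio from $n^{1/2+\varepsilon}$ to $n^{\varepsilon}$, and to $O(\log^2 n/\log\log n)$ in quasi-polynomial time. With two-edge scenarios, we show that the problem is NP-hard to approximate within $n^{1/18-\varepsilon}$. The same hardness holds for Directed Steiner Forest. For unit costs and single-edge scenarios, we show that the approximation threshold is exactly 2.

## 1. Introduction

An instance consists of a simple balanced bipartite graph $G$ with $n$ vertices and edge set $E$, costs $c:E\to\mathbb Q_{\ge0}$, and a nonempty, explicitly listed family $\mathcal F\subseteq 2^E$ of *scenarios*. A set $X\subseteq E$ is *feasible* if $X\setminus F$ contains a perfect matching of $G$ for every $F\in\mathcal F$. We minimize $c(X)$. Feasibility can be tested in polynomial time, so algorithms may assume that their input is feasible.

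The problem was introduced by Adjiashvili, Bindewald and Michaels [1]. Following them, we write **RAP** for the case in which each scenario is a single *vulnerable* edge. An instance of RAP is *uniform* if all edges are vulnerable, and **card-RAP** is RAP with unit costs. We write **RAP₂** for the case in which each scenario consists of two edges. Scenarios with more than one edge were left for future work in [1].

In Directed Steiner Tree (**DST**), one seeks a cheapest subgraph of a digraph in which a given root reaches all given terminals. In Directed Steiner Forest (**DSF**), the subgraph must contain a path for each of a list of ordered pairs.

### Previous results

**RAP.** The paper [1] proves logarithmic hardness and claims an $O(\log n)$-approximation. Hommelsheim, Mühlenthaler and Schaudt [2] deduced from [7] that there is no $\log^{2-\varepsilon}n$-approximation unless $\mathrm{NP}\subseteq\mathrm{ZTIME}(n^{\mathrm{polylog}\,n})$. They report that the authors of [1] agree that the $O(\log n)$ analysis is incorrect.

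The best valid ratio I know of is $O(n^{1/2+\varepsilon})$. It is obtained in [2], using the DSF algorithm of [3], for the problem of augmenting a graph that already has a perfect matching. It extends to RAP by first buying a cheapest perfect matching.

**DSF.** The best known hardness in terms of $n$ is the factor $2^{\log^{1-\varepsilon}n}$ of Dodis and Khanna [8], assuming that NP has no quasi-polynomial algorithms. See [11] for a recent account. Hardness $n^{\Omega(1)}$ would follow from the Projection Games Conjecture. Hardness polynomial in the number of pairs is known under ETH [9] and under a planted clique hypothesis [10].

**card-RAP.** The paper [1] gives ratio 3, ratio $3/2$ for uniform instances, and NP-hardness for an unspecified constant greater than 1. I know of no later improvement.

### New results

For an instance of RAP, put $k=\min\{|\mathcal F|,n\}$.

**Theorem 1.**

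(a) Suppose that DST with $t$ terminals has an $\alpha(t)$-approximation, where $\alpha$ is nondecreasing. Then RAP has a $(1+32\,\alpha(4k^3))$-approximation. It takes deterministic polynomial time, plus one call to the DST algorithm on a digraph with $O(n^3)$ vertices.

(b) Conversely, DST with $t$ terminals reduces to RAP with $t$ vulnerable edges, and also to uniform RAP. Both reductions preserve costs and increase the number of vertices by a constant factor.

Part (a) is new. Part (b) is the easy direction, and its hardness consequence appears in [2].

DST has a polynomial-time $O(t^\varepsilon)$-approximation for every fixed $\varepsilon>0$ [4], and a quasi-polynomial-time $O(\log^2t/\log\log t)$-approximation [5, 6]. The latter ratio is optimal in quasi-polynomial time, assuming the Projection Games Conjecture and $\mathrm{NP}\not\subseteq\bigcap_{\varepsilon>0}\mathrm{ZPTIME}(2^{n^\varepsilon})$ [5]. Theorem 1 transfers all three statements.

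**Corollary.** RAP has a polynomial-time $O(k^\varepsilon)$-approximation for every fixed $\varepsilon>0$. It has a quasi-polynomial-time $O(\log^2k/\log\log k)$-approximation, which is optimal up to a constant factor under the assumptions of [5].

A second failing edge makes the problem much harder.

**Theorem 2.** For every $0<\varepsilon<1/18$, it is NP-hard to approximate RAP₂ within $n^{1/18-\varepsilon}$. The same holds for DSF on acyclic digraphs with $n$ vertices. The reductions are deterministic and use only costs 0 and 1.

To my knowledge, this is the first polynomial-factor NP-hardness for either problem. It strengthens [8] in both the factor and the assumption. The proof does not use the PCP theorem.

**Theorem 3.** card-RAP has a polynomial-time 2-approximation. For every $\varepsilon>0$, approximating it within $2-\varepsilon$ is NP-hard.

*Remark.* The arXiv version of [2] also states an approximation-preserving reduction from general DSF to the augmentation problem, which is a special case of RAP. By Theorems 1 and 2, no such reduction exists unless P = NP. The $\log^{2-\varepsilon}n$ hardness of RAP is unaffected, because it needs only Theorem 1(b).

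## 2. Matchings and cycles

We use a standard correspondence. For a simple loopless digraph $D=(V,A)$, let $G(D)$ be the bipartite graph with vertices $v^+,v^-$ for $v\in V$. It has an edge $e_v=v^+v^-$ for every $v\in V$, and an edge $u^+v^-$ for every arc $(u,v)$. We identify arcs with their edges, and write $M=\{e_v:v\in V\}$. Every simple bipartite graph with a specified perfect matching $M$ has this form.

Perfect matchings of $G(D)$ correspond to permutations of $V$ that move vertices only along arcs. This gives the following.

**Fact 4.** Perfect matchings of $G(D)$ correspond bijectively to families of vertex-disjoint directed cycles of $D$. The matching consists of the arcs of the cycles, together with $e_v$ for each vertex $v$ on none of them.

For RAP, call $v$ a *terminal* if $e_v$ is vulnerable. The failure of an edge outside $M$ leaves $M$ intact. Hence, for $Y\subseteq A$,

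$$M\cup Y\text{ is feasible}\iff\text{every terminal lies on a directed cycle of }Y. \tag{1}$$

Call such an arc set $Y$ *protecting*.

## 3. Single failures: proof of Theorem 1

A protecting set splits into strong components. Each component contains an out-tree and an in-tree with a common root. A DST instance can buy both kinds of tree, but it cannot directly force the two trees serving a terminal to have the same root.

Two observations overcome this. First, it suffices for the two roots to operate at the same distance *scale*, since they can then be joined cheaply. Second, there are only $O(\log k)$ scales. The condition "at some scale, both directions are served" therefore has a conjunctive normal form of polynomial size. Each clause becomes a DST terminal.

### 3.1 Construction

Let $M$ be a cheapest perfect matching, and write $G=G(D)$. Let $K$ be the set of terminals, so $|K|\le k$. Let $C^*$ be the minimum cost of a protecting set.

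An optimal solution $X^*$ contains a perfect matching, and $M\cup X^*$ is feasible. Thus, by (1),

$$c(M)\le \mathrm{OPT},\qquad C^*\le\mathrm{OPT}. \tag{2}$$

If $K$ is empty, return $M$. Otherwise, let $\rho(v)$ be the cost of a cheapest directed cycle through $v\in K$, and let $\Delta=\max_{v\in K}\rho(v)$. Then

$$\Delta\le C^*\le k\Delta .$$

If $\Delta=0$, return $M$ together with these cycles. Otherwise define

$$J=\lceil2\log_2k\rceil+1,\qquad R_j=2^j\Delta/k\quad(0\le j<J).$$

We have $R_{J-1}\ge k\Delta$ and $2^J\le4k^2$. Put

$$\delta(u,v)=\max\{\operatorname{dist}_D(u,v),\operatorname{dist}_D(v,u)\}.$$

This function is symmetric and satisfies the triangle inequality. Call $(r,j)$ *admissible* if $r\in K$, $0\le j<J$ and $\rho(r)\le R_j$.

The DST instance has a new root $o$ and the following parts.

* For each admissible $(r,j)$, take a copy $D^+_{r,j}$ of $D$, and a copy $D^-_{r,j}$ with all arcs reversed. Arcs keep their costs. Add an *opening arc* of cost $5R_j$ from $o$ to the copy of $r$ in each of these two digraphs.
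* For each $v\in K$ and each $\sigma=(\sigma_0,\dots,\sigma_{J-1})\in\{+,-\}^J$, create a DST terminal $\tau_{v,\sigma}$. For every admissible $(r,j)$ with $\delta(r,v)\le R_j$, add an arc of cost 0 from the copy of $v$ in $D^{\sigma_j}_{r,j}$ to $\tau_{v,\sigma}$.

There are at most $4k^3$ DST terminals and $O(n^3)$ vertices. Each copy of $D$ can be entered only through its opening arc.

### 3.2 Analysis

**Lemma 5.** The DST instance has a solution of cost at most $32C^*$.

*Proof.* Take an optimal protecting set, and consider its strong components $H$ that contain a terminal. There are at most $k$ of them. Each contains a cycle, and they are arc-disjoint.

For each $H$, choose a terminal $r$ in $H$, and let $j$ be least with $R_j\ge c(H)$. Such a $j$ exists because $c(H)\le k\Delta$, and it satisfies $R_j\le2c(H)+\Delta/k$. The pair $(r,j)$ is admissible, since $\rho(r)\le c(H)$.

Buy both opening arcs of $(r,j)$ and both copies of $H$. This costs

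$$10R_j+2c(H)\le22\,c(H)+10\Delta/k .$$

Every terminal $v$ in $H$ has $\delta(r,v)\le c(H)\le R_j$, and both of its copies are reached. So every $\tau_{v,\sigma}$ can be reached at no further cost. Summing over $H$ gives at most $22C^*+10\Delta\le32C^*$. ∎

**Lemma 6.** From any DST solution $S$, one can compute in polynomial time a protecting set of cost at most $c(S)$.

*Proof.* Let $O_j$ be the set of $r$ for which $S$ contains an opening arc of $(r,j)$. Join two elements $r,r'\in O_j$ if $\delta(r,r')\le2R_j$, and choose a spanning tree in each connected component of this graph. Let $Y$ consist of:

1. all arcs of $D$ that have a copy, reversed or not, in $S$;
2. a cheapest cycle through $r$, for every $j$ and $r\in O_j$;
3. shortest paths in both directions between the ends of every chosen tree edge.

At scale $j$, items 2 and 3 cost at most $R_j|O_j|+4R_j|O_j|$. The opening arcs pay for this, so $c(Y)\le c(S)$.

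Fix $v\in K$. Say that a sign $\pm$ is *served at scale $j$* if $S$ reaches the copy of $v$ in some $D^\pm_{r,j}$ with $\delta(r,v)\le R_j$. At some scale both signs are served. Otherwise we could choose an unserved sign $\sigma_j$ for every $j$, and $S$ would not reach $\tau_{v,\sigma}$.

At such a scale $j$, there are $r,r'\in O_j$ such that $Y$ contains paths from $r$ to $v$ and from $v$ to $r'$. Moreover,

$$\delta(r,r')\le\delta(r,v)+\delta(v,r')\le2R_j.$$

So $r$ and $r'$ lie in the same chosen tree, and item 3 gives a path from $r'$ to $r$. Hence $v$ lies in the strong component of $r$ in $Y$. By item 2 this component contains a cycle, so each of its vertices lies on a cycle. ∎

Run the DST algorithm, apply Lemma 6, and output $M\cup Y$. By (1), (2) and Lemma 5, this set is feasible and costs at most $(1+32\alpha(4k^3))\,\mathrm{OPT}$. This proves part (a).

### 3.3 The converse

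Take a DST instance with root $r$. For each terminal $v$, add a vertex $v'$ and arcs $(v,v')$, $(v',r)$ of cost 0. Call the resulting digraph $D$. A cycle through $v'$ consists of these two arcs and a path from $r$ to $v$ in the original digraph.

In $G(D)$, give $M$ cost 0 and make the edges $e_{v'}$ vulnerable. We may add $M$ to any solution for free. By (1), solutions of the two instances then correspond at equal cost.

For uniform RAP, also attach to each original vertex a directed 2-cycle of cost 0 through a new private vertex, and make all edges vulnerable. These 2-cycles protect all vertices other than the $v'$, and their arcs lie on no other cycle. This proves part (b). ∎

## 4. Double failures: proof of Theorem 2

A *gate instance* is a layered digraph together with a list of *demands*. Its vertices are called *gates*. Its arcs are called *links*, and each goes from one layer to the next. Each demand has a source in the first layer and a sink in the last. A set of gates is *feasible* if, for every demand, it contains all gates of some path from the source to the sink.

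Exact Cover asks whether a given family of subsets of a universe $U$ has a subfamily that partitions $U$. It is NP-complete [17].

**Proposition 7.** Fix an integer $d\ge13$. From an Exact Cover instance, one can compute in polynomial time a prime $p\ge7$ and a gate instance with at most $p^{6d+3}$ gates such that:

* if an exact cover exists, some feasible set has size at most $p^{5d+3}$;
* otherwise, every feasible set has size greater than $p^{16d/3-1}$.

In the construction, a path chooses a subfamily one set at a time, while carrying two fingerprints of its partial sum. Each gate exposes one fingerprint and stores the other under a mask. A true exact cover then needs only one exposed value for each choice of the other gate coordinates. In the other direction, a small set of gates supports only a few partial sums well, and a poorly supported sum rarely passes two consecutive gates.

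To keep paths from switching between demands, we use the convexity device of Behrend [13], as in layered graphs with unique paths [14]. See [12] for related path systems in network design. Lemma 9 is a standard Johnson-type bound. A bound of this kind was used for online DSF in [11].

### 4.1 Construction

By padding with empty sets, assume that the sets are $S_1,\dots,S_N$ and that $U\subseteq\{0,\dots,N-1\}$. Put $L=2N+2$. Choose a prime $p$ with

$$40dL^{3d+2}<p\le80dL^{3d+2}.$$

Let $q=p^d$ and $\mathbb F=\mathbb F_q$. Since $d$ is fixed, $q$ is polynomial in $N$, and both $p$ and the field can be found by exhaustive search.

Define polynomials over $\mathbb F$ of degree less than $N$ by

$$a_i(\xi)=\sum_{e\in S_i}\xi^e,\qquad a_*(\xi)=\sum_{e\in U}\xi^e .$$

For $\beta\in\{0,1\}^N$, the *partial sums* of $\beta$ are $g_i=\beta_1a_1+\dots+\beta_ia_i$, with $g_0=0$. Since $p>N$, the vector $\beta$ describes an exact cover if and only if $g_N=a_*$.

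**Tests.** A *test* is a tuple $\omega=(r_0,r_1,s,t)\in\mathbb F^4$. Its two *masks* and its *direction* are

$$\pi_0=s,\qquad\pi_1=s+r_0r_1,\qquad y(\omega)=(t,\;t^2+r_0+r_1,\;t^3+s)\in\mathbb F^3 .$$

The direction determines $t$, $s$ and $r_0+r_1$. For a polynomial $g$, write $g[\omega]=(g(r_0),g(r_1))$.

**Tags.** Identify the additive group $\mathbb F^3$ with $(\mathbb Z/p\mathbb Z)^{3d}$. For $x\in\mathbb F^3$, let $\hat x\in\{0,\dots,p-1\}^{3d}$ be its integer representative. Define the set of *tags* and the *step* of a test by

$$\mathcal T=\{0,\dots,Lp-1\}^{3d}\times\{0,\dots,3dLp^2-1\},$$

$$\theta(\omega)=\bigl(\hat y,\|\hat y\|_2^2\bigr)\in\mathbb Z^{3d+1},\qquad\text{where }y=y(\omega).$$

By the choice of $p$,

$$L|\mathcal T|=3dL^{3d+2}p^2q^3\le p^3q^3. \tag{3}$$

**Gates.** The gates are all tuples $(j,z,r,v,\mu)$ with layer $0\le j<L$, tag $z\in\mathcal T$, and $r,v,\mu\in\mathbb F$. By (3), there are at most $p^{6d+3}$ of them.

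For a test $\omega$, a *state* $u=(u_0,u_1)\in\mathbb F^2$, and $b=j\bmod2$, define the gate

$$\gamma_j(z,\omega,u)=(j,\;z,\;r_b,\;u_b,\;u_{1-b}+\pi_b).$$

For fixed $j,z,\omega$, this is an injective function of $u$.

**Links.** For every test $\omega$, state $u$ and tag $z$ such that $z'=z+\theta(\omega)$ lies in $\mathcal T$, include the links

$$\gamma_{2i}(z,\omega,u)\to\gamma_{2i+1}(z',\omega,u)\qquad(0\le i\le N),$$

$$\gamma_{2i-1}(z,\omega,u)\to\gamma_{2i}(z',\omega,u+\beta_i\,a_i[\omega])\qquad(1\le i\le N,\ \beta_i\in\{0,1\}).$$

**Demands.** There is one demand for each $(x,\omega)\in\mathbb F^3\times\mathbb F^4$. Put $z_j=(\hat x,0)+j\,\theta(\omega)$, which lies in $\mathcal T$ for $0\le j<L$. The source and sink of the demand are

$$\gamma_0(z_0,\omega,(0,0))\qquad\text{and}\qquad\gamma_{L-1}(z_{L-1},\omega,a_*[\omega]).$$

The whole construction takes time polynomial in $q$, and hence in $N$.

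### 4.2 Paths and completeness

**Lemma 8.** The paths from the source to the sink of demand $(x,\omega)$ are exactly the sequences

$$\gamma_j\bigl(z_j,\omega,g_{\lfloor j/2\rfloor}[\omega]\bigr),\qquad 0\le j<L,$$

where $g_0,\dots,g_N$ are the partial sums of some $\beta\in\{0,1\}^N$ with $g_N[\omega]=a_*[\omega]$.

*Proof.* Each such sequence is a path by construction.

Conversely, take a path from the source to the sink. For $1\le j\le L-1$, let $\omega^j$ be a test that generates its $j$-th link. Write $y^j=y(\omega^j)$ and $y=y(\omega)$. Comparing the tags at the two ends gives

$$\sum_j\hat y^j=(L-1)\hat y,\qquad\sum_j\|\hat y^j\|^2=(L-1)\|\hat y\|^2 .$$

Expanding the squares gives $\sum_j\|\hat y^j-\hat y\|^2=0$. So every $\omega^j$ has the same $t$, $s$ and $r_0+r_1$ as $\omega$.

Now follow the path from the source. Suppose that its gate in layer $j-1$ is $\gamma_{j-1}(z_{j-1},\omega,u)$. This gate records one of $r_0,r_1$, and $\omega^j$ must agree with $\omega$ in that coordinate. Hence $\omega^j=\omega$. By injectivity, the link is generated from the same state $u$. The next gate therefore has the stated form, with one bit $\beta_i$ chosen whenever $j=2i$.

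Finally, injectivity at the sink gives $g_N[\omega]=a_*[\omega]$. ∎

Suppose that $\beta$ describes an exact cover, with partial sums $g_i$. Take all gates of the form

$$\bigl(j,z,r,g_{\lfloor j/2\rfloor}(r),\mu\bigr).$$

By Lemma 8, this set is feasible. By (3), its size is $L|\mathcal T|q^2\le p^{5d+3}$. This proves the first assertion of Proposition 7.

### 4.3 Two estimates

Put

$$\eta=q^{-1/3},\qquad \ell=\frac{q^{1/3}}{40N}.$$

Fix a set $B$ of at most $\ell q^5$ gates. For a tag $z$, let $\bar z\in\mathbb F^3$ be its first $3d$ coordinates reduced modulo $p$. The tags of demand $(x,\omega)$ satisfy $\bar z_j=x+j\,y(\omega)$. Define

$$B_j=\{(\bar z,r,v,\mu):(j,z,r,v,\mu)\in B\}\subseteq\mathbb F^6,$$

so that $|B_j|\le\ell q^5$. For a polynomial $g$ of degree less than $N$, define

$$A_j(g)=\{(x,r,\mu)\in\mathbb F^3\times\mathbb F\times\mathbb F:(x,r,g(r),\mu)\in B_j\}.$$

Call $g$ *heavy in layer $j$* if $|A_j(g)|\ge\eta q^5$.

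**Lemma 9.** At most $2\ell/\eta$ polynomials are heavy in any one layer.

*Proof.* Suppose that $h\ge1$ polynomials are heavy in layer $j$. For $w=(x,r,v,\mu)\in B_j$, let $m(w)$ be the number of them that satisfy $g(r)=v$. Then

$$\Sigma:=\sum_wm(w)\ge h\eta q^5.$$

Two distinct polynomials agree at fewer than $N$ values of $r$, so they share at most $Nq^4$ points $w$. Thus $\sum_wm(w)^2\le\Sigma+h^2Nq^4$. By Cauchy–Schwarz,

$$\Sigma^2\le\ell q^5(\Sigma+h^2Nq^4).$$

Dividing by $\Sigma^2$ gives

$$1\le\frac{\ell}{h\eta}+\frac{\ell N}{q\eta^2}=\frac{\ell}{h\eta}+\frac1{40}.$$

Hence $h\le2\ell/\eta$. ∎

The next lemma uses Weil's bound [15, Theorem 5.38]. If $\psi$ is a nontrivial additive character of $\mathbb F_q$, and $P\in\mathbb F_q[\xi]$ has degree $e\ge1$ coprime to $q$, then

$$\Bigl|\sum_{t\in\mathbb F_q}\psi(P(t))\Bigr|\le(e-1)\sqrt q.$$

**Lemma 10.** Let $g:\mathbb F\to\mathbb F$ be any function, let $j$ be an integer, and let $Q_0,Q_1\subseteq\mathbb F^5$ each have size at most $\eta q^5$. Choose $(x,\omega)\in\mathbb F^3\times\mathbb F^4$ uniformly, and put $y=y(\omega)$. Then the probability that both

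$$(x+jy,\;r_0,\;g(r_1)+\pi_0)\in Q_0\quad\text{and}\quad(x+(j+1)y,\;r_1,\;g(r_0)+\pi_1)\in Q_1$$

hold is at most $4\eta^2$.

*Proof.* The point $x+jy$ is uniform and independent of $\omega$, so we may assume $j=0$.

*Step 1: average over $x$ and $t$.* Fix $r_0,r_1,s$. For $b\in\{0,1\}$, let $f_b(x)$ be the indicator of $(x,r_b,g(r_{1-b})+\pi_b)\in Q_b$, and let $m_b=\mathbb E_xf_b(x)$.

A nontrivial character of $\mathbb F^3$ has the form $\chi(y)=\psi(\lambda\cdot y)$ with $\lambda\ne0$. As a polynomial in $t$, the expression $\lambda\cdot y(\omega)$ has degree 1, 2 or 3. Since $p>3$, Weil's bound gives $|\mathbb E_t\chi(y)|\le2/\sqrt q$. By Fourier expansion, Cauchy–Schwarz and Parseval's identity,

$$\mathbb E_{x,t}\,f_0(x)f_1(x+y)=\sum_\chi\overline{\widehat{f_0}(\chi)}\,\widehat{f_1}(\chi)\,\mathbb E_t\chi(y)\le m_0m_1+\frac2{\sqrt q}\sqrt{m_0m_1}. \tag{4}$$

*Step 2: average over $r_0,r_1,s$.* Define

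$$\phi_b(r,w)=\Pr_x\bigl[(x,r,w-g(r))\in Q_b\bigr].$$

Each $\phi_b$ takes values in $[0,1]$ and has mean at most $\eta$ on $\mathbb F^2$. Substitute $w=s+g(r_0)+g(r_1)$. Then $(r_0,r_1,w)$ is uniform on $\mathbb F^3$, and

$$m_0=\phi_0(r_0,w),\qquad m_1=\phi_1(r_1,w+r_0r_1).$$

Both $m_0$ and $m_1$ have expectation at most $\eta$, so $\mathbb E\sqrt{m_0m_1}\le\eta$.

Let $W(r_0,w)=q^{-1}\sum_{r\in\mathbb F}\phi_1(r,w+r_0r)$. For uniform $(r_0,w)$, the $q$ values $w+r_0r$ are uniform and pairwise independent. Hence $\mathbb EW\le\eta$ and $\operatorname{Var}W\le\eta/q$. Also $\operatorname{Var}\phi_0\le\eta$. It follows that

$$\mathbb E[m_0m_1]=\mathbb E[\phi_0W]\le\eta^2+\sqrt{\operatorname{Var}\phi_0\cdot\operatorname{Var}W}\le\eta^2+\frac{\eta}{\sqrt q}.$$

Averaging (4) bounds the probability by $\eta^2+3\eta/\sqrt q$. This is at most $4\eta^2$, because $\eta\ge q^{-1/2}$. ∎

### 4.4 Soundness

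Suppose that there is no exact cover. We show that $B$ is not feasible.

Let $H_0=\{0\}$. For $1\le i\le N$, let $H_i$ be the set of polynomials that are heavy in layer $2i$ or in layer $2i+1$. By Lemma 9,

$$|H_i|\le\kappa:=\frac{4\ell}{\eta}=\frac{q^{2/3}}{10N}.$$

This also holds for $i=0$, since $q^{2/3}\ge p>40N$. For $1\le i\le N$, define

$$C_i=\{g,\ g+a_i:g\in H_{i-1}\}\setminus H_i .$$

Then $|C_i|\le2\kappa$. The sets $H_i$ and $C_i$ depend on $B$, but not on any particular demand.

Choose a demand $(x,\omega)$ uniformly at random. Suppose that $B$ contains a path for it, with partial sums $g_0,\dots,g_N$ as in Lemma 8. We have $g_N\ne a_*$, because there is no exact cover. Either $g_N\in H_N$, or there is a least $i\ge1$ with $g_i\notin H_i$, in which case $g_i\in C_i$. So one of the following events occurs.

**(i)** Some $g\in H_N\setminus\{a_*\}$ satisfies $g(r_0)=a_*(r_0)$.

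Each such $g$ agrees with $a_*$ at fewer than $N$ points. So this event has probability at most $\kappa N/q\le1/10$.

**(ii)** For some $i$ and some $g\in C_i$, both $\gamma_{2i}(z_{2i},\omega,g[\omega])$ and $\gamma_{2i+1}(z_{2i+1},\omega,g[\omega])$ belong to $B$.

For fixed $i$ and $g$, this implies the event of Lemma 10 with $j=2i$, $Q_0=A_{2i}(g)$ and $Q_1=A_{2i+1}(g)$. Both sets have size less than $\eta q^5$, since $g\notin H_i$. By a union bound, event (ii) has probability at most

$$N\cdot2\kappa\cdot4\eta^2=8/10.$$

Thus $B$ serves a random demand with probability at most $9/10$, and is not feasible. Every feasible set therefore has size greater than

$$\ell q^5=\frac{q^{16/3}}{40N}\ge p^{16d/3-1}.$$

This proves Proposition 7. ∎

### 4.5 From gates to DSF and RAP₂

Replace each gate $\gamma$ by an arc $(\gamma^{\rm in},\gamma^{\rm out})$ of cost 1. Replace each link $\gamma\to\tilde\gamma$ by an arc $(\gamma^{\rm out},\tilde\gamma^{\rm in})$ of cost 0. A demand with source $\gamma$ and sink $\tilde\gamma$ becomes the pair $(\gamma^{\rm in},\tilde\gamma^{\rm out})$. This is an acyclic DSF instance whose optimum is the minimum size of a feasible set of gates.

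For RAP₂, add a hub vertex $o$. Add arcs of cost 0 from $o$ to every $\gamma^{\rm in}$ of the first layer, and from every $\gamma^{\rm out}$ of the last layer to $o$. Call the resulting digraph $D$. In $G(D)$, give $M$ cost 0. For each DSF pair $(a,b)$, list the scenario $\{e_a,e_b\}$.

We may assume that a solution $X$ contains all edges of cost 0. Every cycle of $D$ passes through $o$, so a family of vertex-disjoint cycles has at most one member. By Fact 4, $X$ survives the scenario $\{e_a,e_b\}$ exactly when its arcs contain a single cycle through both $a$ and $b$. This holds exactly when they contain a path from $a$ to $b$ that avoids $o$. So the RAP₂ and DSF instances have the same optimum.

Both instances have $n\le4p^{6d+3}+2\le p^{6d+4}$ vertices. The two bounds in Proposition 7 differ by the factor $p^{d/3-4}$. For $d\ge1/\varepsilon$,

$$(6d+4)\Bigl(\frac1{18}-\varepsilon\Bigr)\le\frac d3+\frac29-6<\frac d3-4 .$$

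An $n^{1/18-\varepsilon}$-approximation for either problem would therefore decide Exact Cover. If the constructed instance is infeasible, we answer "no" without calling the algorithm. This proves Theorem 2. ∎

## 5. Unit costs: proof of Theorem 3

### 5.1 The algorithm

Let $\nu=n/2$. Compute a perfect matching $M$ with the minimum number $m$ of vulnerable edges, and write $G=G(D)$.

Any feasible set $X$ contains a perfect matching, which has at least $m$ vulnerable edges. The ends of these edges have degree at least 2 in $X$. Summing degrees over one side of $G$ gives

$$\mathrm{OPT}\ge\nu+m .$$

Maintain a partition of $V(D)$ into parts that are strongly connected by the arcs bought so far. Start with singletons. While some terminal $v$ forms a singleton part, do the following:

1. Contract all parts.
2. Find a simple directed cycle through $v$ in the contracted digraph.
3. Buy its arcs and merge the parts on it.

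The cycle in step 2 exists because, by (1), $v$ lies on a cycle of $D$.

There are at most $m$ iterations. An iteration that buys $\lambda$ arcs lowers the number of parts by $\lambda-1$. So the set $Y$ of bought arcs has size at most $\nu-1+m$. At the end, each terminal lies in a strongly connected part with at least two vertices, so $Y$ is protecting. Finally,

$$|M\cup Y|\le2\nu+m-1<2\,\mathrm{OPT}.$$

### 5.2 Hardness

We use the theorem of Dinur, Guruswami, Khot and Regev [16] in its gap form. Let $h\ge3$ and $\zeta>0$ be fixed, and consider $h$-uniform hypergraphs with nonnegative vertex weights of total 1. It is NP-hard to distinguish those with a vertex cover of weight at most $1/(h-1)+\zeta$ from those in which every vertex cover has weight at least $1-\zeta$.

Taking $h$ large and $\zeta$ small gives the gap "at most $\epsilon$ versus at least $1-\epsilon$" for any fixed small $\epsilon>0$. Let $(U,\mathcal E,w)$ be such an instance. By taking two disjoint copies with halved weights, we may assume that every vertex cover has at least two vertices. Put

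$$W=\lceil(2|U|+3|\mathcal E|+1)/\epsilon\rceil,\qquad\lambda_u=\lfloor Ww_u\rfloor+1\quad(u\in U).$$

The following digraph $D$ adapts the set cover reduction of [1]. It has a hub $o$. For each $u\in U$, it has a directed path $P_u$ on $\lambda_u$ vertices and an arc from $o$ to the first vertex of $P_u$. For each hyperedge $f$, it has a terminal $t_f$, an arc $(t_f,o)$, and an arc to $t_f$ from the last vertex of each $P_u$ with $u\in f$. Consider card-RAP on $G(D)$ with vulnerable edges $e_{t_f}$.

*Completeness.* Suppose that $C$ is a vertex cover of weight at most $\epsilon$. Take $M$, the $\lambda_u$ arcs entering or lying on $P_u$ for each $u\in C$, and two suitable arcs for each terminal. By (1), this set is feasible. Its size is

$$1+3|\mathcal E|+\sum_{u\in U}\lambda_u+\sum_{u\in C}\lambda_u\le(1+2\epsilon)W .$$

*Soundness.* Let $X$ be any feasible set, not necessarily containing $M$. For each hyperedge $f$, choose a perfect matching $M_f\subseteq X$ that avoids $e_{t_f}$. All cycles of $D$ pass through $o$. By Fact 4, $M_f$ therefore corresponds to a single cycle, consisting of $o$, one path $P_{u(f)}$ with $u(f)\in f$, and $t_f$.

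The set $C=\{u(f):f\in\mathcal E\}$ is a vertex cover. For each $u\in C$, the set $X$ contains the $\lambda_u$ arcs entering or lying on $P_u$. Since $|C|\ge2$, every path $P_u$ is avoided by at least one of the chosen cycles. So $X$ also contains $e_v$ for every vertex $v$ of every $P_u$. If all vertex covers have weight at least $1-\epsilon$, then

$$|X|\ge\sum_{u\in U}\lambda_u+\sum_{u\in C}\lambda_u\ge(2-\epsilon)W .$$

The gap $(2-\epsilon)/(1+2\epsilon)$ tends to 2 as $\epsilon\to0$. This proves Theorem 3. ∎

## 6. Open questions

By Theorem 1, RAP has a polynomial-time polylogarithmic approximation if and only if DST has one. The exponent $1/18$ in Theorem 2 has not been optimized. The ratio $3/2$ of [1] for uniform card-RAP is not improved here.
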